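# The Kolmogorov backward equation for stochastic 3D-Navier–Stokes equations with finitely many forced modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Navier–Stokes equations on the torus, at arbitrary viscosity, with white noise on finitely many Fourier modes whose wave vectors generate $\mathbb Z^3$. Every Markov family of Leray solutions maps bounded measurable functions to $C^\infty$-functions on $H^1$. These solve the Kolmogorov backward equation classically for all positive times, whether or not trajectories become singular. Every such family has exactly one invariant measure and converges to it exponentially fast in total variation. Moreover, at almost every time the laws of all Leray solutions, Markov or not, lie in a single measure class. Earlier ergodic theorems in three dimensions required noise on all but finitely many modes.

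## 1 Introduction

The backward equation of Kolmogorov [15] describes how expectations of a Markov process depend on time and on the initial state. For a stochastic fluid it is a PDE in infinitely many variables with a superlinear drift. Hutzenthaler & Link [13] solved it in the viscosity sense for Burgers equations and 2D-Navier–Stokes equations with degenerate noise. The standard model of turbulence, however, is three-dimensional and is forced only at a few large scales. For this model we know of neither a regularity theorem for the Kolmogorov equation nor an ergodic theorem. This paper proves both.

Let $\mathbb T^3=\mathbb R^3/(2\pi\mathbb Z)^3$ and $\Lambda=(-\Delta)^{1/2}$. Let $H_s$ be the space of mean-zero divergence-free fields with norm $\|u\|_s=\|\Lambda^su\|_{L^2}$, and put $H=H_0$, $V=H_1$. For $\nu>0$ let $A=-\nu\Delta$, and let $B(u,v)$ be the Leray projection of $-(u\cdot\nabla v+v\cdot\nabla u)$. We consider
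$$dX=\big(-AX+\tfrac12B(X,X)\big)\,dt+\sum_{i=1}^dq_i\,dW^i \tag{1.1}$$
and its Kolmogorov backward equation
$$\partial_tu(t,x)=Du(t,x)\big(-Ax+\tfrac12B(x,x)\big)+\tfrac12\sum_{i=1}^dD^2u(t,x)(q_i,q_i). \tag{1.2}$$

There are two obstacles. First, degenerate Kolmogorov equations can lose regularity even in finite dimensions; see Hairer, Hutzenthaler & Jentzen [9]. Second, solutions of (1.1) are not known to stay regular or to be unique. We therefore work with *Markov families*. Such a family chooses a Leray solution $X^x$ for each $x\in V$ so that the laws $P_t(x,\cdot)$ of $X^x_t$ satisfy the Chapman–Kolmogorov equation at almost all times; see Definitions 5.1 and 5.2.

**Theorem 1.1.** *Let $\nu>0$ and let $\mathcal Z\subset\mathbb Z^3\setminus\{0\}$ be a finite symmetric set which generates the group $\mathbb Z^3$. Let $q_1,\dots,q_d$ span the real divergence-free fields with Fourier support in $\mathcal Z$. Then Markov families exist, and the following holds with constants that do not depend on the family.*

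1. *Every Markov family $(P_t)$ is a Markov semigroup on $V$. For every bounded Borel function $\varphi$ and every $t>0$, the function $u(t,\cdot)=P_t\varphi$ belongs to $C^\infty(V)$, and for all $k\in\mathbb N$*
$$\|D^ku(t,x)\|\le\|\varphi\|_\infty\exp\big(C_k(1+t^{-8/7}+\|x\|_1^{12})\big).$$
*For $x\in H_3$ we have $u(\cdot,x)\in C^1(0,\infty)$, and (1.2) holds.*

2. *Every Markov family has exactly one invariant probability measure $\mu$, and for all $t\ge0$, $x\in V$*
$$\|P_t(x,\cdot)-\mu\|_{TV}\le C(1+\|x\|_0^2)e^{-ct}.$$

3. *There is a probability measure $\mathfrak m$ with full support in $V$ such that, for every Leray solution $X$ and almost every $t$, the law of $X_t$ is equivalent to $\mathfrak m$. For every Markov family, $\mu$ and all $P_t(x,\cdot)$ with $t>0$ are equivalent to $\mathfrak m$.*

Theorem 1.1 is the combination of Propositions 5.4–5.7. It applies, for example, to twelve Brownian motions acting on the modes $|k|=1$. The condition on $\mathcal Z$ is necessary for item 1; see Remark 5.8. We do not prove that the Markov family is unique, and $\mu$ may depend on it.

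Two approaches to such questions have been developed. The first uses smoothing by noise which acts on infinitely many modes. For non-degenerate noise, Da Prato & Debussche [5] used (1.2) to construct an ergodic semigroup for the 3D equations, and Odasso [21] proved exponential mixing. Flandoli & Romito [7] proved the strong Feller property for all Markov selections. Romito [24] showed that these selections mix exponentially and have equivalent invariant measures. Romito & Xu [26] and Albeverio, Debussche & Xu [1] allowed finitely many *unforced* modes. These last two papers are the closest predecessors of Theorem 1.1.

The second approach treats finitely many *forced* modes. Hairer & Mattingly [10, Theorem 2.1], building on Mattingly & Pardoux [18], proved unique ergodicity in two dimensions by means of the asymptotic strong Feller property. See [11] for a general theory and Liu, Xiang & Zhang [17] for a recent application to localized noise. This method follows the linearized flow over an infinite time interval, which is not available in three dimensions. There, the results for finitely many modes include ergodicity of each Galerkin truncation (Romito [23]) and approximate controllability (Shirikyan [27], Nersesyan [19]).

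Our proof fits the infinite iteration of [10] into an arbitrarily short time interval, in the manner of Lebeau & Robbiano [16]. The main ingredient is Proposition 3.4, a lower bound $K^{-CK}$ for the Malliavin matrix at frequencies up to $K$. It shows that smoothing in time $s$ costs at most $\exp(s^{-8/7})$. The probability of a singularity before time $s$ is at most $\exp(-s^{-7/6})$. The gap between these exponents allows us to pass derivatives of every order to Leray solutions by weak–strong uniqueness, a device used for continuity in [7].

### 1.1 Notation

We write $(\cdot,\cdot)$ for the $L^2$-product, $\langle u,v\rangle=(\Lambda u,\Lambda v)$ and $\|\cdot\|=\|\cdot\|_1$. Adjoints and operator norms refer to $V$. The open ball of radius $R$ in $V$ is $\mathbb B_R$, and $\Pi_K$ is the projection onto the modes $|k|\le K$. We put $e_k(y)=e^{ik\cdot y}$ and $Q\omega=\sum_i\omega^iq_i$.

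The space $\Omega_T$ of continuous paths $[0,T]\to\mathbb R^d$ starting at $0$ carries the supremum norm and the Wiener measure. The $C^k$-norm is the supremum of the norms of all Fréchet derivatives of order at most $k$. Mutually singular probability measures have $\|\cdot\|_{TV}$-distance $2$. Constants $c,C$ depend only on $\nu$ and the $q_i$, and $C_k$ may also depend on $k$.

## 2 Main properties of strong solutions

This section collects deterministic short-time estimates. The exponential weights are those of Foias & Temam [8].

**Setting 2.1.** Let $\nu,\mathcal Z,q_i$ be as in Theorem 1.1. Let $x\in V$ and let $\omega$ be a continuous path starting at $0$. A strong solution on $[0,T]$ is an element $X$ of $\mathcal X_T=C([0,T];V)\cap L^2(0,T;H_2)$ such that $v=X-Q\omega$ satisfies
$$v'=-AX+\tfrac12B(X,X),\qquad v_0=x. \tag{2.1}$$
The usual contraction argument gives a unique maximal strong solution $S_t(x,\omega)$, $t<\tau(x,\omega)$. Its $V$-norm is unbounded if $\tau<\infty$. The set $\{\tau>t\}$ is open, and $S_t$ is continuous on it.

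**Lemma 2.2 (Bilinear estimate).** *For $\sigma,L\ge0$ and $G=\exp(\sigma\min\{\Lambda,L\})$ it holds that $\|GB(u,v)\|_0\le C\|Gu\|_{7/4}\|Gv\|$.*

*Proof of Lemma 2.2.* Let $f,g$ be the scalar functions whose Fourier coefficients are the moduli of those of $Gu,Gv$. The function $k\mapsto\min\{|k|,L\}$ is subadditive. Hence the left-hand side is at most
$$C\|f\Lambda g\|_{L^2}+C\|g\Lambda f\|_{L^2}\le C\|f\|_{L^\infty}\|\Lambda g\|_{L^2}+C\|g\|_{L^6}\|\Lambda f\|_{L^3}.$$
The Sobolev embeddings give the claim. ∎

**Lemma 2.3 (Gevrey bounds).** *There are $c_*\in(0,1)$ and $C_*\ge1$ with the following property. Let $R\ge1$, $T\le c_*R^{-8}$, $\|x\|\le R$ and $\sup_{[0,T]}|\omega|\le R$. Then $\tau(x,\omega)>T$. For every $L\ge0$, the solution $X=S(x,\omega)$ and the weights $G_t=\exp(t\min\{\Lambda,L\})$ satisfy*
$$\sup_{t\le T}\|G_tX_t\|<C_*R,\qquad\int_0^T\|G_tX_t\|_{7/4}^2\,dt\le C_*R^2T^{1/4}.$$

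*Proof of Lemma 2.3.* Put $\tilde v=G_tv$. Lemma 2.2 gives
$$\tfrac12\tfrac d{dt}\|\tilde v\|^2+\nu\|\tilde v\|_2^2\le\Big(\|\tilde v\|+CR+C(R+\|\tilde v\|_{7/4})(R+\|\tilde v\|)\Big)\|\tilde v\|_2 .$$
We use $\|\tilde v\|_{7/4}\le\|\tilde v\|^{1/4}\|\tilde v\|_2^{3/4}$ and Young's inequality. Then $y=R^2+\|\tilde v\|^2$ satisfies $y'+\nu\|\tilde v\|_2^2\le Cy^5$. For small $c_*$ this yields $y\le4R^2$ and $\int\|\tilde v\|_2^2\,dt\le CR^2$ up to time $T\wedge\tau$, so $\tau>T$. The same interpolation and Hölder's inequality give the integral bound. ∎

**Setting 2.4.** Let $T\le T_0$, where $T_0$ is a sufficiently small constant. Let $x\in\mathbb B_{T^{-1/9}}$ and $\mathcal O=\{\omega\in\Omega_T:\|\omega\|_\infty<T^{-1/10}\}$. For $\omega\in\mathcal O$ put $X=S(x,\omega)$. By Lemma 2.3,
$$\sup_{t\le T}\|X_t\|<C_*T^{-1/9},\qquad\int_0^T\|X_t\|_{7/4}^2\,dt\le C_*T^{1/36}\le1. \tag{2.2}$$
Let $J_{s,t}$ be the propagator on $V$ of $y'=-Ay+B(X,y)$. For $w\in L^2(s,t;\mathbb R^d)$ put
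$$\mathcal A_{s,t}w=\int_s^tJ_{r,t}Qw(r)\,dr,\qquad\mathcal M_{s,t}=\mathcal A_{s,t}\mathcal A_{s,t}^* .$$

**Lemma 2.5 (Derivatives of the flow).** *Assume Setting 2.4.*

1. *It holds that $\|J_{s,t}\|\le\exp(C\int_s^t\|X_r\|_{7/4}^2dr)$ and $\|J_{s,t}-e^{-(t-s)A}\|\le CT^{1/72}$.*
2. *The map $(x,\omega)\mapsto X\in\mathcal X_T$ is smooth, and its derivative of order $k\ge1$ is bounded by $C_k$. The derivative of $X_T$ in the direction of the path $\int_0^\cdot w$ is $\mathcal A_{0,T}w$.*
3. *The operators $J_{s,t}$ and $\mathcal A_{s,t}$ are $C^1$-functions of $\omega$ in operator norm. They and their derivatives are bounded by $C$.*

*Proof of Lemma 2.5.* By Lemma 2.2, solutions of $y'=-Ay+B(X,y)+f$ satisfy
$$\tfrac d{dt}\|y\|^2+\nu\|y\|_2^2\le C\|X\|_{7/4}^2\|y\|^2+C\|f\|_0^2 . \tag{2.3}$$
The choice $f=0$ gives the first bound in item 1. The choice $f=B(X,e^{-(t-s)A}\xi)$, together with (2.2), gives the second.

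Lemma 2.2 also shows that $B\colon\mathcal X_T\times\mathcal X_T\to L^2(0,T;H)$ is bounded. So (2.1) is a polynomial equation for $v\in L^2(0,T;H_2)\cap W^{1,2}(0,T;H)$. Its linearization is invertible by (2.3), and the implicit function theorem gives smoothness.

The derivatives solve linear equations of the above type. For the derivative of $v$ in the direction of a path $\eta$, the source is $-AQ\eta+B(X,Q\eta)$. For higher derivatives of $X$, and for the derivative of $J_{s,t}\xi$, the source is a sum of values of $B$ at terms that are already bounded in $\mathcal X_T$. Induction with (2.2) and (2.3) gives all bounds. The formula involving $\mathcal A_{0,T}$ is Duhamel's formula. ∎

## 3 Lower bounds for the Malliavin matrix

The goal of this section is Proposition 3.4. We first show that frequency $K$ is reached by brackets of length $O(K)$. Norris-type arguments as in [18, 11] lose a power at each bracket. We avoid this loss by detecting a whole bracket as a single Taylor coefficient.

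### 3.1 Brackets of linear length

Put $B_i=B(q_i,\cdot)$. A *bracket of length* $n\ge0$ is a field $B_{i_1}\cdots B_{i_n}q_{i_0}$. Its frequencies are at most $C(n+1)$.

**Lemma 3.1 (Quantitative bracket condition).** *There is an integer $\bar C$ such that for all integers $K\ge2$ and all $\phi\in V$*
$$\|\Pi_K\phi\|\le K^{\bar CK}\max\{|\langle\phi,\mathfrak b\rangle|:\mathfrak b\text{ is a bracket of length at most }\bar CK\}.$$

*Proof of Lemma 3.1.* We complexify and put $V^k=\{ae_k:a\in\mathbb C^3,\ a\cdot k=0\}$. Let $j\in\mathcal Z$ and $l\in\mathbb Z^3$ be non-parallel. Put $k=j+l$, $D=|j\times l|\ge1$ and $\mathbf n=(j\times l)/D$, and write $y'=\mathbf n\times y/|y|$ for $y\in\{j,l,k\}$.

For $ae_j\in V^j$ and $be_l\in V^l$, the field $B(ae_j,be_l)$ is the projection of $-i[(a\cdot l)b+(b\cdot j)a]e_k$ onto $V^k$. Since $j'\cdot l=D/|j|$ and $l'\cdot j=-D/|l|$, we obtain
$$B(\mathbf ne_j,be_l)=-i(b\cdot j)\mathbf ne_k,\qquad B(j'e_j,\mathbf ne_l)=-\frac{iD}{|j|}\mathbf ne_k,$$
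$$B(j'e_j,l'e_l)=-\frac{iD(|l|^2-|j|^2)}{|j||l||k|}k'e_k .$$
The map $B(\cdot,be_l)\colon V^j\to V^k$ therefore has two properties.

- (a) It is non-zero if $b\ne0$.
- (b) It is bijective if $b\cdot j\ne0$ and $|j|\ne|l|$. For $b=l'$ its inverse then has norm at most $C|l|^2$.

Let $\varrho=\max_{\mathcal Z}|j|$. Apply (a) along $j_0+nj_1$, $n\ge0$, for two non-parallel $j_0,j_1\in\mathcal Z$. This shows that the span of the brackets contains a field $be_l\ne0$ with $|l|$ arbitrarily large. Some $j\in\mathcal Z$ satisfies $b\cdot j\ne0$, and such a $j$ is not parallel to $l$. By (b), the span contains a whole space $V^{l_*}$ with $|l_*|$ arbitrarily large.

Call $l\to l+j$ an *edge* if $j\in\mathcal Z$ is not parallel to $l$ and $|j|\ne|l|$. We claim that every $k\ne0$ is reached from a fixed large $l_*$ by at most $C|k|$ edges.

Suppose first that $|k|$ is large. Since $\mathcal Z$ generates $\mathbb Z^3$, we can join $l_*$ to $k$ by at most $C|k|$ steps from $\mathcal Z$ while staying outside the ball of radius $2\varrho$. A step $l\to l+j$ with $j\parallel l$ is replaced by the three edges
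$$l\to l+\tilde j\to l+\tilde j+j\to l+j,$$
where $\tilde j\in\mathcal Z$ is not parallel to $j$.

For each of the finitely many remaining $k$, choose $j\in\mathcal Z$ not parallel to $k$ with $k\cdot j\le0$. Then $k-nj\to k-(n-1)j$ is an edge for every $n\ge1$. So $k$ is reached from a large mode, which proves the claim.

Now let $|k|\le K$. Write unit vectors of the spaces $V^l$ along the path as linear combinations of brackets. By (b), each edge increases the length by one and multiplies the sum of the moduli of the coefficients by at most $CK^2$. Summing over the $O(K^3)$ modes proves the lemma. ∎

### 3.2 A single time window

**Setting 3.2.** Let $K$ be a sufficiently large integer and put
$$m=\bar CK,\qquad L=K^{12},\qquad\varepsilon=L^{-40m},\qquad V_L=\Pi_LV .$$
Let $N(y)=-Ay+\frac12\Pi_LB(y,y)$. Lemma 2.2 gives
$$\|\Pi_LB(u,v)\|\le CL\|u\|_{7/4}\|v\|. \tag{3.1}$$
Hence $\|N(y)\|\le CL^4$ and $\|DN(y)\|\le CL^3$ on the ball of radius $3L$ in the complexification of $V_L$. On $V_L\times V_L$ we consider
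$$dY=N(Y)\,dt+Q\,dW,\qquad p'=-DN(Y)^*p. \tag{3.2}$$
This system does not explode, because $(B(y,y),y)=0$.

We use the following case of Carbery & Wright [4, Theorem 8]. There is an absolute constant $C$ such that every non-zero polynomial $f$ of degree at most $n$ satisfies, under every log-concave probability density,
$$\mathbb P\big(|f|\le(Cn)^{-n}\|f\|_{L^2}\big)\le\tfrac14 . \tag{3.3}$$

**Lemma 3.3 (Detection of a bracket).** *Assume Setting 3.2. Let $Y_0,p_0$ be deterministic with $\|Y_0\|\le L$, $\|p_0\|\le2$ and $\|\Pi_Kp_0\|\ge\frac1{2K}$. Then*
$$\mathbb P\Big(\max_i\sup_{t\le L^{-16}}|\langle p_t,q_i\rangle|\ge\varepsilon\Big)\ge\tfrac12 .$$

*Proof of Lemma 3.3.* Lemma 3.1 provides $\mathfrak b=B_{i_1}\cdots B_{i_n}q_{i_0}$ with $n\le m$ and $|\langle p_0,\mathfrak b\rangle|\ge K^{-m}/(2K)$.

*Step 1: rescaling.* For $\omega\in\Omega_1$ and small $\lambda\in\mathbb C$, solve on $[0,1]$
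$$v'=\lambda^2N(v+\lambda Q\omega),\qquad p'=-\lambda^2DN(v+\lambda Q\omega)^*p,\qquad(v,p)(0)=(Y_0,p_0).$$
Here all real multilinear maps are extended complex-multilinearly. Put
$$F(\lambda,\omega)=\langle p(1),q_{i_0}\rangle=\sum_{\ell\ge0} F_\ell(\omega)\lambda^\ell .$$
If $\lambda>0$ and $\omega$ is a Brownian motion, then $F(\lambda,\omega)$ has the law of $\langle p_{\lambda^2},q_{i_0}\rangle$ in (3.2).

If $\|\omega\|_\infty\le L$, the bounds in Setting 3.2 show that $F$ is holomorphic and bounded by $C$ for $|\lambda|\le L^{-3}$. Let $M=10m$, and let $F^M$ be the Taylor polynomial of $F$ of degree $M$ in $\lambda$. Cauchy's estimate gives
$$|F-F^M|\le CL^{-50m}\le\varepsilon\qquad\text{for }0\le\lambda\le L^{-8},\ \|\omega\|_\infty\le L. \tag{3.4}$$

*Step 2: the bracket is a coefficient.* For $1\le r\le n$, let $h_r$ be the tent function on $[\frac{r-1}n,\frac rn]$ with slopes $\pm\sqrt n$. Its integral is $\vartheta=\frac14n^{-3/2}$. Let $\eta_r\in\Omega_1$ have component $i_r$ equal to $h_r$ and all other components zero.

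Replace $\omega$ by $\omega+\sum_rg_r\eta_r$. Since $g$ enters only through $\lambda g$, the coefficient $F_\ell$ is a polynomial of degree at most $\ell$ in $g$. We claim that
$$\partial_{g_1}\cdots\partial_{g_n}F_{3n}\equiv\kappa:=(-\vartheta)^n\langle p_0,\mathfrak b\rangle . \tag{3.5}$$
For $n=0$ this means $F_0=\langle p_0,q_{i_0}\rangle$, which is clear. Let $n\ge1$. As $\omega$ is arbitrary, it suffices to consider $g=0$.

Put $y=v+\lambda Q\omega$. Since $h_rh_{r'}=0$ for $r\ne r'$, the equations read
$$v'=\lambda^2N(y)+\lambda^3\sum_rg_rh_rDN(y)q_{i_r}+\tfrac12\lambda^4\sum_rg_r^2h_r^2B(q_{i_r},q_{i_r}),$$
$$p'=-\lambda^2DN(y)^*p-\lambda^3\sum_rg_rh_r(\Pi_LB_{i_r})^*p .$$
For $I\subset\{1,\dots,n\}$, let $v_I,p_I$ be the mixed derivatives in the variables $(g_r)_{r\in I}$ at $g=0$. The terms with $g_r^2$ do not contribute to them. Induction on $|I|$ and Gronwall's lemma give $v_I,p_I=O(\lambda^{3|I|})$ as $\lambda\to0$.

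The corresponding derivative of $\lambda^2DN(y)^*p$ is therefore $O(\lambda^{3|I|+2})$. Hence the limits $\bar p_I=\lim_{\lambda\to0}\lambda^{-3|I|}p_I$ exist. They satisfy $\bar p_\emptyset=p_0$ and, for $I\ne\emptyset$,
$$\bar p_I'=-\sum_{r\in I}h_r(\Pi_LB_{i_r})^*\bar p_{I\setminus\{r\}},\qquad\bar p_I(0)=0 .$$
The supports of the $h_r$ are consecutive, so
$$\bar p_{\{1,\dots,n\}}(1)=(-\vartheta)^n(\Pi_LB_{i_n})^*\cdots(\Pi_LB_{i_1})^*p_0 .$$
All brackets of length at most $m$ lie in $V_L$, and (3.5) follows. For large $K$ we have $|\kappa|\ge L^{-m}$.

*Step 3: anti-concentration.* Let $\omega$ be a Brownian motion, and let $\lambda$ be independent and uniform on $[0,L^{-8}]$. The $\eta_r$ are orthonormal in the Cameron–Martin space. Thus $\omega=\omega'+\sum_rg_r\eta_r$, where $g$ is standard Gaussian and independent of $\omega'$. We condition on $\omega'$. Then $F^M$ is a polynomial of degree at most $2M$ in $(\lambda,g)$.

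By (3.5) and Gaussian integration by parts, the polynomial $\lambda\mapsto\mathbb E_g[g_1\cdots g_nF^M]$ has the coefficient $\kappa$ at $\lambda^{3n}$. An expansion in Legendre polynomials shows that the coefficients of a polynomial of degree at most $M$ are bounded by $(M+1)8^M$ times its $L^2(0,1)$-norm. The Cauchy–Schwarz inequality now gives
$$\|F^M\|_{L^2}\ge(M+1)^{-1}8^{-M}L^{-24m}|\kappa| .$$
By (3.3), with probability at least $\frac34$ we have $|F^M|\ge L^{-M-25m}\ge2\varepsilon$. Also $\mathbb P(\|\omega\|_\infty>L)\le\frac14$. So (3.4) yields $\mathbb P(|F|\ge\varepsilon)\ge\frac12$. The same bound must then hold for some fixed $\lambda\in(0,L^{-8}]$. ∎

### 3.3 The bound for the full equation

**Proposition 3.4 (Lower bound for the Malliavin matrix).** *Assume Setting 2.4. Let $K\ge1/T$ be an integer and let $[s,t]\subset[0,T]$ with $t-s\ge K^{-9}$. For all $\omega\in\mathcal O$ outside a set of probability at most $e^{-K^2}$, it holds that*
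$$\langle\mathcal M_{s,t}\phi,\phi\rangle\ge K^{-CK}\|\phi\|^2\qquad\text{for all }\phi\in V\text{ with }\|\Pi_K\phi\|\ge\|\phi\|/K .$$

*Proof of Proposition 3.4.* We use Setting 3.2 and put $t_*=t-L^{-12}$. Let $Y$ solve (3.2) on $[t_*,t]$. Its initial value is $\Pi_LX_{t_*}$ if $\tau>t_*$, and $0$ otherwise. Let $J^L$ be the propagator of $y'=DN(Y)y$.

*Step 1: the Galerkin error.* Let $\omega\in\mathcal O$ and apply Lemma 2.3 on $[t-K^{-9},t]$ with $R=K$. This gives $\|GX\|\le CK$ and $\int\|GX\|_{7/4}^2\le1$ on that interval. For $r\in[t_*,t]$ put $\xi=J_{r,\cdot}q_i$. Lemma 2.2 yields
$$\tfrac d{dt}\|G\xi\|^2\le C(1+\|GX\|_{7/4}^2)\|G\xi\|^2,$$
so $\|G\xi\|\le C$. On $[t_*,t]$ the weight multiplies the modes $|k|>L$ by at least $e^{K^3/2}$. Therefore
$$\|X-\Pi_LX\|+\|\xi-\Pi_L\xi\|\le CKe^{-K^3/2}.$$

The bound on $N$ shows that $\|Y\|\le CK\le L$ on $[t_*,t]$. The differences satisfy
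$$(\Pi_LX-Y)'=N(\Pi_LX)-N(Y)+\tfrac12\Pi_LB(X+\Pi_LX,X-\Pi_LX),$$
$$(\Pi_L\xi-J^L_{r,\cdot}q_i)'=DN(Y)(\Pi_L\xi-J^L_{r,\cdot}q_i)+\Pi_LB(X,\xi-\Pi_L\xi)+\Pi_LB(\Pi_L\xi,X-Y).$$
We apply (3.1) and Gronwall's lemma, noting that $CL^3(t-t_*)\le1$. This gives
$$\|J_{r,t}q_i-J^L_{r,t}q_i\|\le CL^4e^{-K^3/2}\le\varepsilon/4\qquad(t_*\le r\le t). \tag{3.6}$$

*Step 2: a net.* Let $\mathcal N$ be an $\varepsilon^2$-net of the ball of radius $2$ in $V_L$. Since $\dim V_L\le CL^3$ and $\log(1/\varepsilon)\le CK\log K$, we may assume $|\mathcal N|\le\exp(K^2L^3)$. Divide $[t_*,t]$ into $L^4$ windows of length $L^{-16}$.

For each point of $\mathcal N$, let $p$ be the adapted solution of (3.2) which starts from that point at time $t_*$. Call a window *bad* if $(Y,p)$ satisfies the hypotheses of Lemma 3.3 at its left end and $\max_i|\langle p,q_i\rangle|<\varepsilon$ throughout the window. Given the past, each window is bad with probability at most $\frac12$. So outside an event of probability
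$$|\mathcal N|\,2^{-L^4}\le e^{-K^2},$$
every point of $\mathcal N$ has a window which is not bad.

*Step 3: conclusion.* Let $\omega\in\mathcal O$ lie outside this event. Let $\|\phi\|=1$ and $\|\Pi_K\phi\|\ge1/K$. The function $p^\phi_r=(J^L_{r,t})^*\Pi_L\phi$ solves the second equation of (3.2). On $[t_*,t]$ the propagator of that equation is within $\frac1{8K}$ of the identity.

Choose a point of $\mathcal N$ within $\varepsilon^2$ of $p^\phi_{t_*}$. The solution $p$ starting there satisfies $\|p-p^\phi\|\le2\varepsilon^2$, and $(Y,p)$ satisfies the hypotheses of Lemma 3.3 at all times in $[t_*,t]$. By Step 2, $|\langle p_r,q_i\rangle|\ge\varepsilon$ for some $r$ and $i$.

The function $p^\phi$ is Lipschitz with constant $CL^3$. Hence $|\langle p^\phi,q_i\rangle|\ge\varepsilon/2$ on a subinterval of length $\varepsilon^2$. With (3.6) we obtain
$$\langle\mathcal M_{s,t}\phi,\phi\rangle=\sum_i\int_s^t\langle J_{r,t}q_i,\phi\rangle^2dr\ge\varepsilon^4/16\ge K^{-CK}.\qquad∎$$

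## 4 Regularity estimates

In this section we turn Proposition 3.4 into a smoothing estimate for strong solutions, Theorem 4.2.

We use two standard facts from Malliavin calculus. First, a Lipschitz map from $\Omega_T$ to a separable Hilbert space belongs to $\mathbb D^{1,2}$. The Hilbert–Schmidt norm of its Malliavin derivative is at most $C$ times the operator norm of its Gâteaux derivative, which exists almost everywhere. Indeed, a bounded linear map $\ell$ on $\Omega_T$ has squared Hilbert–Schmidt norm $\mathbb E\|\ell(W)\|^2$ on the Cameron–Martin space.

Second, let $\partial_w$ denote the derivative in the direction $\int_0^\cdot w$. By [20, Proposition 1.3.1], for real $F\in\mathbb D^{1,2}$ and $w\in\mathbb D^{1,2}(L^2(0,T;\mathbb R^d))$,
$$|\mathbb E[\partial_wF]|\le\|F\|_{L^2}\|w\|_{\mathbb D^{1,2}} . \tag{4.1}$$

Let $\chi(\omega)=\psi(T^{1/10}\|\omega\|_\infty)$, where $\psi$ equals $1$ on $[0,\frac14]$, vanishes on $[\frac12,\infty)$ and is affine in between.

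**Proposition 4.1 (Exact compensation of the initial variation).** *Assume Setting 2.4 and let $\xi\in V$. There is $w\in\mathbb D^{1,2}(L^2(0,T;\mathbb R^d))$, vanishing on $\{\chi=0\}$, such that*
$$\mathcal A_{0,T}w=\chi J_{0,T}\xi\quad\text{a.s. on }\mathcal O,\qquad\|w\|_{\mathbb D^{1,2}}\le\exp(CT^{-10/9})\|\xi\|.$$

*Proof of Proposition 4.1.* Put $n_0=\lceil2T^{-10/9}\rceil$ and $t_{n_0}=0$. For $n\ge n_0$ put
$$t_{n+1}=t_n+n^{-1.9},\qquad K_n=\lceil n^{0.96}\rceil,\qquad\beta_n=\exp(-n^{0.98}).$$
Then $t_n\le T$ and $K_n\ge1/T$. Write $J_n,\mathcal A_n,\mathcal M_n$ for the operators of the interval $[t_n,t_{n+1}]$. On $\mathcal O$ we use the regularized controls of [10]. Starting from $\rho_{n_0}=\xi$, define
$$\mathcal R_n=\beta_n(\mathcal M_n+\beta_n)^{-1},\qquad w_n=\mathcal A_n^*(\mathcal M_n+\beta_n)^{-1}J_n\rho_n,\qquad\rho_{n+1}=\mathcal R_nJ_n\rho_n .$$
We extend $w_n$ by zero outside its interval and put $\Gamma_n=J_{n+1}\mathcal R_n$. Since $\rho_{n+1}=J_n\rho_n-\mathcal A_nw_n$, we have
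$$J_{0,T}\xi-\mathcal A_{0,T}\sum_{j<n}w_j=J_{t_{n+1},T}J_n\rho_n,\qquad J_n\rho_n=\Gamma_{n-1}\cdots\Gamma_{n_0}J_{n_0}\xi . \tag{4.2}$$

*Step 1: contraction.* Let $E_n\subset\mathcal O$ be the event on which the bound of Proposition 3.4 holds for $K_n$ and $[t_n,t_{n+1}]$. For a unit vector $\zeta$, the vector $\phi=\mathcal R_n\zeta$ satisfies $\|\phi\|\le1$ and $\langle\mathcal M_n\phi,\phi\rangle\le\beta_n$. On $E_n$ it follows that either $\|\Pi_{K_n}\phi\|\le1/K_n$ or $\|\phi\|^2\le K_n^{CK_n}\beta_n\le K_n^{-2}$. Thus $\|\Pi_{K_n}\mathcal R_n\|\le1/K_n$. Lemma 2.5 gives
$$\|\Gamma_n\|\le CT^{1/72}+K_n^{-1}+\exp\big(-\nu K_n^2(n+1)^{-1.9}\big)\le e^{-1}\quad\text{on }E_n .$$

On all of $\mathcal O$ we have $\|\Gamma_n\|\le\|J_{n+1}\|$. By Lemma 2.5 and (2.2), every product of distinct factors $\|J_j\|$ is at most $C$. With $Z_n=\exp(-\sum_{n_0\le j<n}1_{E_j})$ we conclude that
$$\|J_n\rho_n\|\le CZ_n\|\xi\|.$$
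If $n\ge2n_0$, then $Z_n\le e^{1-n/2}$ unless some $E_j$ with $j\ge n/2$ fails. Within $\mathcal O$, this exception has probability at most $\sum_{j\ge n/2}e^{-K_j^2}\le Ce^{-n}$. Hence for all $n\ge n_0$
$$\mathbb E[1_{\mathcal O}Z_n^2]\le Ce^{2n_0-n}. \tag{4.3}$$

*Step 2: the cost.* By Lemma 2.5, the $\omega$-derivative of $\Gamma_j$ is bounded by $C/\beta_j$. The operator $\mathcal A_n^*(\mathcal M_n+\beta_n)^{-1}$ is bounded by $\beta_n^{-1/2}$, and its derivative by $C\beta_n^{-2}$.

We apply the product rule to (4.2). There are at most $n+2$ terms, and each loses at most one contraction factor. Therefore
$$\|w_n\|+\|D_\omega w_n\|\le Cn\beta_n^{-2}Z_n\|\xi\|\quad\text{on }\mathcal O .$$
The map $\chi w_n$, extended by zero, is Lipschitz on $\Omega_T$. By (4.3),
$$\|\chi w_n\|_{\mathbb D^{1,2}}\le Cn\exp(2n^{0.98}+n_0-n/2)\|\xi\| .$$
So $w=\sum_n\chi w_n$ converges in $\mathbb D^{1,2}$ and has norm at most $Ce^{n_0}\|\xi\|$. Letting $n\to\infty$ in (4.2) gives the asserted identity. ∎

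**Theorem 4.2 (Short-time smoothing).** *For every $k\in\mathbb N$ there is $s_k>0$ such that for every $s\in(0,s_k]$ there is a Borel function $\Xi_s\colon\Omega_s\to[0,1]$ with the following properties.*

1. *It holds that $\mathbb E[1-\Xi_s]\le\exp(-s^{-7/6})$.*
2. *If $\Xi_s(\omega)>0$ and $x\in\mathbb B_{s^{-1/10}}$, then $\tau(x,\omega)>s$ and $\sup_{t\le s}\|S_t(x,\omega)\|\le1/s$.*
3. *For every bounded Borel function $g$ on $V$, the function $U_sg(x)=\mathbb E[\Xi_s\,g(S_s(x,W))]$ is of class $C^k$, and*
$$\|U_sg\|_{C^k(\mathbb B_{s^{-1/10}})}\le\exp(s^{-8/7})\|g\|_\infty .$$

*Proof of Theorem 4.2.* Put $T=s/(k+1)$ and $Ug(x)=\mathbb E[\chi\,g(X_T)]$. Assume first that $g$ is smooth with bounded derivatives. We claim that for $1\le j\le k+1$ and $T^{-1/10}\le R\le T^{-1/9}$,
$$\|Ug\|_{C^j(\mathbb B_R)}\le C_k\exp(CT^{-10/9})\|g\|_{C^{j-1}(\mathbb B_{C_*R})}. \tag{4.4}$$

We differentiate under the expectation in unit directions $\xi_1,\dots,\xi_j$ and write $J=J_{0,T}$. By Lemmas 2.3 and 2.5, every resulting term is bounded by $C_k\|g\|_{C^{j-1}(\mathbb B_{C_*R})}$, except
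$$\mathbb E\big[\chi\,D^jg(X_T)(J\xi_1,\dots,J\xi_j)\big]. \tag{4.5}$$
Let $\tilde\chi$ be a Lipschitz cut-off of $\|\omega\|_\infty$ which is supported in $\mathcal O$ and equals $1$ near the support of $\chi$. Put
$$F=\tilde\chi\,D^{j-1}g(X_T)(J\xi_2,\dots,J\xi_j),$$
and let $w$ be the control of Proposition 4.1 for $\xi_1$. By Lemma 2.5, $\partial_wF$ differs from the integrand in (4.5) by at most $C_k\|g\|_{C^{j-1}(\mathbb B_{C_*R})}\|w\|_{L^2(0,T)}$. Hence (4.1) proves (4.4).

Let $\Xi_s$ be the product of the values of $\chi$ at the $k+1$ consecutive increments of $\omega$ of length $T$. Independence of the increments gives $U_s=U^{k+1}$. For small $s$ we have
$$\mathbb E[1-\Xi_s]\le C_k\exp(-cT^{-6/5})\le\exp(-s^{-7/6}),\qquad C_*^{k+1}T^{-1/10}\le T^{-1/9}\le1/s .$$
With Lemma 2.3 this proves items 1 and 2. Applying (4.4) $k+1$ times gives the bound of item 3 for smooth $g$, even in the $C^{k+1}$-norm.

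Finally, fix a constant and consider the $C^k$-functions on a ball whose derivatives up to order $k$ are bounded and Lipschitz with that constant. This class is closed under pointwise limits, by the Arzelà–Ascoli theorem on finite-dimensional slices and Taylor's formula. The Borel functions with $|g|\le1$ are generated by pointwise limits from the smooth cylinder functions with $|g|\le1$. So item 3 holds for all of them. ∎

## 5 Application

We now apply Theorem 4.2 to Leray solutions and prove Theorem 1.1.

### 5.1 Leray solutions and Markov families

We use a pathwise energy inequality, as in Romito [25].

**Definition 5.1 (Leray solution).** Let $X$ be weakly continuous in $H$, with paths in $L^2_{loc}([0,\infty);V)$, and adapted to a filtration for which $W$ is a Brownian motion. Put $z=QW$ and $v=X-z$. We call $X$ a *Leray solution* if, almost surely, $v$ solves the equation in (2.1) weakly and
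$$\|v_t\|_0^2+2\nu\int_s^t\|v\|^2dr\le\|v_s\|_0^2+2\int_s^t\big(-Az+B(z,v)+\tfrac12B(z,z),v\big)\,dr \tag{5.1}$$
holds for $s=0$, for almost every $s>0$, and for all $t\ge s$.

A time $s$ is *admissible* for a path if $X_s\in V$ and (5.1) holds for all $t\ge s$. Put $W^s=W_{s+\cdot}-W_s$. Weak–strong uniqueness states that for admissible $s$
$$X_{s+t}=S_t(X_s,W^s)\qquad\text{for }t<\tau(X_s,W^s). \tag{5.2}$$
The classical proof (see [22]) applies path by path, because the terms containing $z$ are affine in $v$ and have smooth coefficients. For the difference $e$ of the two solutions it gives
$$\|e_t\|_0^2+2\nu\int_0^t\|e\|^2dr\le C\int_0^t\|S\|_{L^\infty}\|e\|_0\|e\|\,dr,$$
and Gronwall's lemma applies since $S\in L^2(H_2)$.

Let $\mathcal E=\sum_i\|q_i\|_0^2$ and let $X_0=x$ be deterministic. Add to (5.1), with $s=0$, the finite-dimensional Itô formula for $2(v,z)+\|z\|_0^2$. Localization and Fatou's lemma then give
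$$\mathbb E\|X_t\|_0^2+2\nu\,\mathbb E\int_0^t\|X_r\|^2dr\le\|x\|_0^2+\mathcal Et . \tag{5.3}$$

**Definition 5.2 (Markov family).** A *Markov family* consists of Leray solutions $X^x$ with $X_0^x=x$, $x\in V$, such that the laws $P_t(x,\cdot)$ of $X_t^x$ depend measurably on $(t,x)$ and have the following property. For every $x\in V$ and almost every $s>0$,
$$P_{s+t}\varphi(x)=\mathbb E[P_t\varphi(X_s^x)]\quad\text{for all }t\ge0\text{ and all bounded Borel }\varphi\colon H\to\mathbb R. \tag{5.4}$$

The right-hand side makes sense because $X^x_s\in V$ almost surely for almost every $s$. Condition (5.4) is weaker than the almost sure Markov property of [7, 25].

### 5.2 The Kolmogorov backward equation

**Lemma 5.3 (Removal of exceptional times).** *For every Markov family, the map $(t,x)\mapsto P_t(x,\cdot)$ is continuous in total variation on $(0,\infty)\times V$. Moreover, $P_t(x,V)=1$ and (5.4) hold at all times.*

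*Proof of Lemma 5.3.* Let $|g|\le1$, let $s$ be small and let $x\in\mathbb B_{s^{-1/10}}$. Theorem 4.2 and (5.2) give
$$|\mathbb E[g(X_s^x)]-U_sg(x)|\le\exp(-s^{-7/6}). \tag{5.5}$$
Take $g=P_{t-s}\varphi$ with $|\varphi|\le1$, and let $s<t$ be a time at which (5.4) holds for both $x$ and $y$. If $x,y\in\mathbb B_{s^{-1/10}}$, then
$$\|P_t(x,\cdot)-P_t(y,\cdot)\|_{TV}\le2\exp(-s^{-7/6})+\exp(s^{-8/7})\|x-y\| .$$
So for every $t_0>0$ the functions $P_t\varphi$ with $t\ge t_0$ and $|\varphi|\le1$ are equicontinuous on $V$.

Next let $h>0$ be small. Choose $s\in(0,h)$ such that (5.4) holds at both $s$ and $s+h$. With $g=P_{t-s}\varphi$ we have
$$P_t\varphi(x)=\mathbb E[g(X_s^x)],\qquad P_{t+h}\varphi(x)=\mathbb E[g(X^x_{s+h})].$$
By (5.2), $X_r^x\to x$ in $V$ almost surely as $r\to0$. Hence both expressions differ from $g(x)$ by $o(1)$ as $h\to0$, uniformly in $\varphi$ and in $t\ge 2t_0$. This proves the continuity.

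The last two assertions hold at almost all times, and by continuity they hold at all times. ∎

**Proposition 5.4 (Classical solutions).** *Item 1 of Theorem 1.1 holds.*

*Proof of Proposition 5.4.* The semigroup property is part of Lemma 5.3. Let $|\varphi|\le1$, $k\ge2$ and $R\ge1$. For integers $j\ge j_0=\lceil\max\{1/s_k,2/t,(R+1)^{10}\}\rceil$ put $f_j=U_{1/j}P_{t-1/j}\varphi$. By (5.5) and Theorem 4.2, on $\mathbb B_{R+1}$ we have
$$\|f_j-P_t\varphi\|_{C^0}\le\exp(-j^{7/6}),\qquad\|f_j\|_{C^k}\le\exp(j^{8/7}).$$
The Landau–Kolmogorov inequality on line segments and polarization give
$$\|f_{j+1}-f_j\|_{C^{k-1}(\mathbb B_R)}\le C_k\exp\big(-j^{7/6}/k+(j+1)^{8/7}\big).$$
The right-hand side is summable. Thus $P_t\varphi\in C^{k-1}(\mathbb B_R)$, with norm at most $C_k+\exp(j_0^{8/7})$. This proves the smoothness and the stated bound.

Now let $x\in H_3$ and $g=u(t,\cdot)$, and write $\mathcal Lg(x)$ for the right-hand side of (1.2). We have $\|e^{-rA}B(y,y')\|_3\le Cr^{-1/2}\|y\|_3\|y'\|_3$. By the contraction principle, there is a deterministic $h_0>0$ such that $X^x$ is continuous and uniformly bounded in $H_3$ on $[0,h_0\wedge\sigma]$, where $\sigma=\inf\{r:|W_r|\ge1\}$.

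Itô's formula in $V$ applies up to this time, and $\mathbb P(\sigma<h)=o(h)$. Therefore
$$u(t+h,x)-u(t,x)=\mathbb E\int_0^{h\wedge\sigma}\mathcal Lg(X^x_r)\,dr+o(h)=h\,\mathcal Lg(x)+o(h).$$
The function $u$ is continuous in $t$, and its first three space derivatives are locally bounded. Approximation by difference quotients shows that $t\mapsto\mathcal Lu(t,\cdot)(x)$ is continuous. A continuous function with a continuous right derivative is of class $C^1$, so (1.2) holds. ∎

### 5.3 Exponential mixing

**Proposition 5.5 (Mixing in total variation).** *Item 2 of Theorem 1.1 holds.*

*Proof of Proposition 5.5.* *Step 1: a Lyapunov function.* Put $\mathcal V(x)=\|x\|_0^2$. The semigroup property and (5.3) give $P_1\mathcal V\le P_t\mathcal V+\mathcal E$ for $t\le1$. Inserting this into (5.3) yields $P_1\mathcal V\le(1+2\nu)^{-1}\mathcal V+\mathcal E$. So there is $b>0$ such that $P_n\mathcal V\le\frac12\mathcal V+b$ for all large integers $n$.

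*Step 2: a small set.* By Proposition 5.4 there is a small $r>0$ such that $\|P_1(x,\cdot)-P_1(y,\cdot)\|_{TV}\le1$ for $x,y\in\mathbb B_r$. Let $\mathcal V(x)\le8b$ and suppose that $\sup_{[0,n]}|W|\le\delta$. For small $\delta$, inequality (5.1) gives
$$\nu\int_0^n\|v\|^2dt\le8b+C\delta^2n .$$
If $n$ is large and $\delta$ is small, there is thus an admissible time $s<n$ with $\|v_s\|<r/2$. The strong solution starting at that time satisfies
$$\tfrac12\tfrac d{dt}\|v\|^2+\nu\|v\|_2^2\le C(\delta+\|v\|)\|v\|_2^2+C\delta\|v\|_2 .$$
For small $r$ and $\delta\ll r$, the norm $\|v\|$ cannot reach $r/2$. Hence (5.2) gives $X^x_n\in\mathbb B_r$.

Put $p=\mathbb P(\sup_{[0,n]}|W|\le\delta)>0$ and $P=P_{n+1}$. We have shown that
$$\|P(x,\cdot)-P(y,\cdot)\|_{TV}\le2-p^2\qquad\text{if }\mathcal V(x)+\mathcal V(y)\le8b .$$

*Step 3: contraction.* We follow [12]. Put $\beta=p^2/(12b)$ and $\|\lambda\|_\beta=\int(1+\beta\mathcal V)\,d|\lambda|$ for signed measures $\lambda$. Let $a=\mathcal V(x)+\mathcal V(y)$. By Steps 1 and 2,
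$$\|P(x,\cdot)-P(y,\cdot)\|_\beta\le\begin{cases}2-p^2/2&\text{if }a\le8b,\\2+\frac34\beta a&\text{if }a>8b.\end{cases}$$
Both bounds are at most $\theta(2+\beta a)$ for a constant $\theta<1$. Integrating over the Jordan decomposition of a difference of probability measures shows that $P$ is a contraction for $\|\cdot\|_\beta$.

Its fixed point $\mu$ is invariant under every $P_t$, since $P_t$ commutes with $P$. The exponential bound follows. It also excludes any other invariant probability measure. ∎

### 5.4 Equivalence of laws

We use the approximate controllability theorem of Shirikyan [27], in the form for generating sets $\mathcal Z$ due to Nersesyan [19]. It states that for all $t,\delta>0$ and $x,y\in H_3$ there is an absolutely continuous path $\omega$ such that $\tau(x,\omega)>t$ and $\|S_t(x,\omega)-y\|<\delta$.

**Proposition 5.6 (One measure class).** *Item 3 of Theorem 1.1 holds.*

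*Proof of Proposition 5.6.* Consider the sub-Markov semigroup
$$\hat P_t(x,\Gamma)=\mathbb P\big(\tau(x,W)>t,\ S_t(x,W)\in\Gamma\big).$$
Strong solutions enter $H_3$ immediately, by Lemma 2.3. Controllability and the continuity of $S_t$ therefore show that each $\hat P_t(x,\cdot)$ with $t>0$ has full support. Moreover, $\hat P_t(\cdot,\Gamma)$ is continuous, because it is the locally uniform limit of $U_s\hat P_{t-s}1_\Gamma$ as $s\to0$.

We argue as in Khasminskii [14]. If $\hat P_t(x,\Gamma)=0$ for one pair $(t,x)$ with $t>0$, these two facts give $\hat P_{t'}(\cdot,\Gamma)\equiv0$ for $0<t'<t$. The semigroup property extends this to all $t'>0$. So all these kernels are equivalent to $\mathfrak m=\hat P_1(0,\cdot)/\hat P_1(0,V)$.

Let $X$ be a Leray solution. By Fubini's theorem there is a countable dense set $\mathcal S$ of times which are almost surely admissible. For $s\in\mathcal S$ with $s<t$, identity (5.2) gives
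$$\mathbb P(X_t\in\Gamma)\ge\mathbb E[\hat P_{t-s}(X_s,\Gamma)].$$
Hence $\mathfrak m$ is absolutely continuous with respect to the law of $X_t$ for every $t>0$.

For the converse, fix a path. Each admissible time $s$ is the left end of an open interval $(s,s+\tau(X_s,W^s))$. Only countably many admissible times lie in none of these intervals, so the intervals cover almost every $t$. Each covered time is also covered by an interval with left end in $\mathcal S$. By Fubini's theorem, for almost every $t$ and all $\Gamma$,
$$\mathbb P(X_t\in\Gamma)\le\sum_{s\in\mathcal S,\ s<t}\mathbb E[\hat P_{t-s}(X_s,\Gamma)].$$
The right-hand side vanishes if $\mathfrak m(\Gamma)=0$.

For a Markov family, Lemma 5.3 extends this to every $t>0$. The identity $\mu=\mu P_1$ gives the claim for $\mu$. ∎

### 5.5 Existence of Markov families

Markov selections are constructed in [7, 25]. We give a direct construction for Definition 5.2, using the compactness strategy of [5] and a cut-off of the type introduced in [3].

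**Proposition 5.7 (Existence).** *There exists a Markov family.*

*Proof of Proposition 5.7.* Multiply the nonlinearity in (1.1) by $\psi(\|X\|/(4n))$. By Lemma 2.2 the modified equation is globally well posed in $V$. It defines a Markov semigroup $P^n$, and its solutions satisfy (5.3). They coincide with the strong solutions of (1.1) as long as $\|X\|\le n$.

In particular, (5.5) holds for the modified equation once $n\ge1/s$. The proof of Lemma 5.3 then gives the following. For each $(t,x)\in(0,\infty)\times V$ and $\delta>0$ there is a neighbourhood of $(t,x)$ on which, for all large $n$,
$$\|P^n_{t'}(y,\cdot)-P^n_t(x,\cdot)\|_{TV}\le\delta . \tag{5.6}$$

We next show that $(P^n_t(x,\cdot))_n$ is tight in $V$. By (5.3) and (5.6), there is $R\ge1$ such that $P^n_{t'}(x,\mathbb B_R)\ge1-3\delta$ for all $t'$ near $t$ and all large $n$. Take $t'=t-s$ with $s$ small, and let $L\to\infty$ in Lemma 2.3. It follows that for large $n$ the compact set $\{y:\|e^{s\Lambda}y\|\le C_*R\}$ has $P_t^n(x,\cdot)$-measure at least $1-4\delta$.

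A diagonal argument and (5.6) give a subsequence along which $P_t^n(x,\cdot)$ converges weakly in $V$ to a measure $P_t(x,\cdot)$, for all $(t,x)$. The limit depends continuously on $(t,x)$ for $t>0$. By (5.6), we also have $P^n_t\varphi(y_n)\to P_t\varphi(y)$ whenever $y_n\to y$ and $\varphi\in C_b(V)$. So the Chapman–Kolmogorov equation passes to the limit.

It remains to realize $P_t(x,\cdot)$ by a Leray solution. Fix $x$. The modified equations satisfy the usual energy bounds uniformly in $n$. By the compactness argument of Flandoli & Gatarek [6], a further subsequence converges in law, jointly with $W$, in $C([0,\infty);H_{-2})\cap L^2_{loc}([0,\infty);H)$.

By (5.3), the cut-off factor tends to $1$ in measure. The right-hand side of the energy identity converges, because $(B(z,v),v)=-(v\cdot\nabla z,v)$. Lower semicontinuity then gives (5.1). Hence the limit is a Leray solution with marginals $P_t(x,\cdot)$. ∎

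**Remark 5.8 (The condition on $\mathcal Z$ is necessary).** Suppose that $\mathcal Z$ generates a proper subgroup of $\mathbb Z^3$. Then all $q_i$ are invariant under some non-trivial translation of $\mathbb T^3$. Let $\Gamma\subsetneq V$ be the closed subspace of fields invariant under this translation.

Strong solutions are unique both forward and backward in time. Backward uniqueness follows from Bardos & Tartar [2], because the difference $e$ of two strong solutions satisfies $\|e'+Ae\|_0\le f(t)\|e\|$ with $f\in L^2$. Hence $S_t(x,\omega)\in\Gamma$ if and only if $x\in\Gamma$.

For small $t>0$, identity (5.2) and Lemma 2.3 now give $P_t1_\Gamma\ge\frac34$ on $\Gamma\cap\mathbb B_1$ and $P_t1_\Gamma\le\frac14$ on $\mathbb B_1\setminus\Gamma$. So $P_t1_\Gamma$ is discontinuous for every Markov family.

## Bibliography

[1] S. Albeverio, A. Debussche, L. Xu. Exponential mixing of the 3D stochastic Navier–Stokes equations driven by mildly degenerate noises. *Appl. Math. Optim.* 66 (2012).

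[2] C. Bardos, L. Tartar. Sur l'unicité rétrograde des équations paraboliques et quelques questions voisines. *Arch. Rational Mech. Anal.* 50 (1973).

[3] T. Caraballo, J. Real, P. E. Kloeden. Unique strong solutions and V-attractors of a three dimensional system of globally modified Navier–Stokes equations. *Adv. Nonlinear Stud.* 6 (2006).

[4] A. Carbery, J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* 8 (2001).

[5] G. Da Prato, A. Debussche. Ergodicity for the 3D stochastic Navier–Stokes equations. *J. Math. Pures Appl.* 82 (2003).

[6] F. Flandoli, D. Gatarek. Martingale and stationary solutions for stochastic Navier–Stokes equations. *Probab. Theory Related Fields* 102 (1995).

[7] F. Flandoli, M. Romito. Markov selections for the 3D stochastic Navier–Stokes equations. *Probab. Theory Related Fields* 140 (2008).

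[8] C. Foias, R. Temam. Gevrey class regularity for the solutions of the Navier–Stokes equations. *J. Funct. Anal.* 87 (1989).

[9] M. Hairer, M. Hutzenthaler, A. Jentzen. Loss of regularity for Kolmogorov equations. *Ann. Probab.* 43 (2015).

[10] M. Hairer, J. C. Mattingly. Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing. *Ann. of Math.* 164 (2006).

[11] M. Hairer, J. C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. *Electron. J. Probab.* 16 (2011).

[12] M. Hairer, J. C. Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. *Progr. Probab.* 63 (2011).

[13] M. Hutzenthaler, R. Link. The Kolmogorov backward equation for stochastic Burgers equations and for stochastic 2D-Navier-Stokes equations. arXiv:2204.05240.

[14] R. Z. Khasminskii. Ergodic properties of recurrent diffusion processes and stabilization of the solution to the Cauchy problem for parabolic equations. *Theory Probab. Appl.* 5 (1960).

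[15] A. Kolmogoroff. Über die analytischen Methoden in der Wahrscheinlichkeitsrechnung. *Math. Ann.* 104 (1931).

[16] G. Lebeau, L. Robbiano. Contrôle exact de l'équation de la chaleur. *Comm. Partial Differential Equations* 20 (1995).

[17] Z. Liu, S. Xiang, Z. Zhang. Exponential mixing for the stochastic Navier–Stokes equation with localized noise. arXiv:2608.28964.

[18] J. C. Mattingly, É. Pardoux. Malliavin calculus for the stochastic 2D Navier–Stokes equation. *Comm. Pure Appl. Math.* 59 (2006).

[19] V. Nersesyan. Approximate controllability of Lagrangian trajectories of the 3D Navier–Stokes system by a finite-dimensional force. *Nonlinearity* 28 (2015).

[20] D. Nualart. *The Malliavin Calculus and Related Topics*, 2nd ed. Springer, 2006.

[21] C. Odasso. Exponential mixing for the 3D stochastic Navier–Stokes equations. *Comm. Math. Phys.* 270 (2007).

[22] J. C. Robinson, J. L. Rodrigo, W. Sadowski. *The Three-Dimensional Navier–Stokes Equations*. Cambridge University Press, 2016.

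[23] M. Romito. Ergodicity of the finite dimensional approximation of the 3D Navier–Stokes equations forced by a degenerate noise. *J. Stat. Phys.* 114 (2004).

[24] M. Romito. Analysis of equilibrium states of Markov solutions to the 3D Navier–Stokes equations driven by additive noise. *J. Stat. Phys.* 131 (2008).

[25] M. Romito. An almost sure energy inequality for Markov solutions to the 3D Navier–Stokes equations. *Quad. Mat.* 25 (2010).

[26] M. Romito, L. Xu. Ergodicity of the 3D stochastic Navier–Stokes equations driven by mildly degenerate noise. *Stochastic Process. Appl.* 121 (2011).

[27] A. Shirikyan. Approximate controllability of three-dimensional Navier–Stokes equations. *Comm. Math. Phys.* 266 (2006).
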